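\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}

\title{Commensurated subgroups of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every commensurated subgroup of a lattice in a simple Lie group of real rank at least $2$ is finite or has finite index. This is the conjecture of Margulis and Zimmer for these groups, and it includes the cocompact lattices. The same holds for irreducible lattices in higher rank semisimple Lie groups with a Kazhdan factor, and we classify the commensurated subgroups of the corresponding $S$-arithmetic groups. These results follow from a cocycle superrigidity theorem whose target is an arbitrary totally disconnected group. The main step shows that, in the presence of a commuting group with spectral gap, the exponential growth rate of indices along a cocycle is the logarithm of a rational number. Along a flow it must then vanish.
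\end{abstract}

\maketitle

\section{Introduction}

Many rigidity theorems for higher rank lattices say that a quantity which could grow exponentially along the group is in fact bounded. Lafforgue's strong property (T) \cite{Lafforgue} gives a conclusion of this kind for linear representations whose growth rate is small. De la Salle \cite{dlS} proved it for all lattices in higher rank groups, and its Banach space versions have since been pushed much further; see \cite{Yao}, and \cite{dLdlS} for isometric actions. In the work of Brown, Fisher and Hurtado on Zimmer's conjecture \cite{BFH}, the quantity is the derivative of an action on a manifold. One shows first that its growth is subexponential, and then, by strong property (T), that it is bounded. This article treats the totally disconnected counterpart of that problem, in which the derivative is replaced by the index of a subgroup.

Two subgroups of a group are \emph{commensurable} if their intersection has finite index in both. An element $\gamma$ \emph{commensurates} a subgroup $\Lambda$ if $\gamma\Lambda\gamma^{-1}$ is commensurable with $\Lambda$, and $\Lambda\subset\Gamma$ is \emph{commensurated} if this holds for every $\gamma\in\Gamma$. Normal subgroups are commensurated, and so is $\mathrm{SL}_n(\Z)$ in $\mathrm{SL}_n(\Z[\frac1p])$. In the late 1970s Margulis and Zimmer asked whether, in an $S$-arithmetic group of higher rank, every infinite commensurated subgroup is of this second kind, that is, $S'$-arithmetic for some $S'\subset S$. We refer to \cite{SW} for the history. For a lattice in a real Lie group, the expected positive answer says that Margulis' normal subgroup theorem holds for all commensurated subgroups.

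Venkataramana \cite{Venky} settled the case of subgroups that are already known to contain an arithmetic group. Shalom and Willis \cite{SW} proved the conjecture for a large class of Chevalley groups, including $\mathrm{SL}_n(\Z)$ for $n\geq3$. Their proof rests on bounded generation by unipotent subgroups. Cocompact lattices have no nontrivial unipotent elements, and the anisotropic arithmetic groups are not boundedly generated \cite{CRRZ}. As far as we know, the conjecture was not known for any cocompact lattice. See \cite{CS,BFMvL} for related results and for the link with the Greenberg--Shalom question.

Throughout, a \emph{semisimple Lie group} is connected, with finite center and without compact factors. A \emph{Kazhdan factor} is a simple factor with property (T); every simple factor of real rank $\geq2$ is one. A lattice in $G$ is \emph{irreducible} if it has dense image in the quotient of $G$ by every nontrivial closed connected normal subgroup. We abbreviate \emph{totally disconnected locally compact} to tdlc.

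\begin{thm}\label{thm:MZ}
Let $G$ be a semisimple Lie group of real rank $\geq2$ with at least one Kazhdan factor, and let $\Gamma\subset G$ be an irreducible lattice. Every commensurated subgroup of $\Gamma$ is finite or has finite index.
\end{thm}

This applies to every lattice in $\mathrm{SL}_n(\R)$ or $\mathrm{SL}_n(\mathbf C)$ for $n\geq3$, in $\mathrm{Sp}_{2n}(\R)$ for $n\geq2$, and in $\mathrm{SU}(p,q)$ for $p,q\geq2$. An equivalent formulation is that every action of $\Gamma$ on a connected locally finite graph is proper or has finite orbits.

We prove more. The next statement is what Shalom and Willis call the outer commensurator-normalizer property. For $H=\mathrm{PGL}_d(\Q_p)$ it gives back the non-archimedean case of Margulis' superrigidity theorem for $\Gamma$, but $H$ is not assumed to be linear.

\begin{thm}\label{thm:tdlc}
Let $\Gamma$ be as in Theorem \ref{thm:MZ} and let $\varphi\colon\Gamma\to H$ be a homomorphism to a tdlc group. Then $\varphi(\Gamma)$ normalizes a compact open subgroup of $H$. Consequently, either $\varphi(\Gamma)$ is relatively compact, or $\varphi$ has finite kernel and discrete image.
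\end{thm}

Both theorems come from a statement about cocycles. Let $H$ be a second countable tdlc group and $U\subset H$ a compact open subgroup. Let a locally compact second countable group $G$ act on a standard probability space $(X,\mu)$ preserving $\mu$, and let $\alpha\colon G\times X\to H$ be a Borel cocycle. Put $U^g(x)=\alpha(g,x)^{-1}U\alpha(g,x)$.

\begin{defn}\label{defn:exponent}
The cocycle $\alpha$ is \emph{square-integrable} if, for every $g\in G$, the function $\log[U^g:U^g\cap U]$ belongs to $L_2(X)$. The \emph{exponent} of $g$ is then
\[\lambda(g)=\lim_{n\to\infty}\frac1n\int_X\log[U^{g^n}:U^{g^n}\cap U]\,d\mu.\]
\end{defn}

The limit exists by subadditivity, and neither notion depends on $U$. When $X$ is a point, the exponent is the logarithm of a value of Willis' scale function \cite{Willis,Moller}.

\begin{thm}\label{thm:main}
Let $G$ be a semisimple Lie group of real rank $\geq2$ with property (T). Suppose that $G$ acts on $(X,\mu)$ preserving $\mu$, and that every simple factor is ergodic. For every square-integrable cocycle $\alpha\colon G\times X\to H$ to a second countable tdlc group, there is a measurable map $x\mapsto V(x)$ to the compact open subgroups of $H$ such that, for every $g\in G$,
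\[V(gx)=\alpha(g,x)V(x)\alpha(g,x)^{-1}\quad\text{for almost every }x.\]
\end{thm}

For algebraic groups $H$ over $\Q_p$ this belongs to Zimmer's cocycle superrigidity \cite{Zimmer}. The known proofs use algebraic varieties or buildings on which $H$ acts, and a general tdlc group offers neither. We follow the two-step plan of \cite{BFH}. The second step, from subexponential growth to boundedness, needs only property (T). The new idea is in the first step, and it is the following arithmetic constraint on exponents. A group acting on $(X,\mu)$ has \emph{spectral gap} if it has no almost invariant vectors in $L_2^0(X)$, the space of functions of mean zero.

\begin{thm}\label{thm:quantization}
Let $F$ be a finitely generated group, and let $\Z\times F$ act on $(X,\mu)$ preserving $\mu$. Assume that the generator $T$ of $\Z$ is weakly mixing and that $F$ has spectral gap. For every square-integrable cocycle of $\Z\times F$ to a second countable tdlc group, $e^{\lambda(T)}$ is a rational number.
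\end{thm}

In higher rank, a singular one-parameter subgroup $(a_t)$ commutes with a free group that has spectral gap. So $\lambda(a_t)=t\lambda(a_1)$ lies in a countable set for all $t>0$, and therefore vanishes.

\subsection*{$S$-arithmetic groups}
Let $k$ be a number field, $S_\infty$ its set of archimedean places, and $\bG$ a connected, simply connected, absolutely almost simple $k$-group. For a finite set of places $S\supset S_\infty$, a subgroup of $\bG(k)$ is \emph{$S$-arithmetic} if it is commensurable with $\bG(\cO_S)$.

\begin{thm}\label{thm:Sarithmetic}
Assume that $\prod_{v\in S_\infty}\bG(k_v)$ has real rank $\geq2$ and a noncompact factor with property (T). Let $\Gamma\subset\bG(k)$ be $S$-arithmetic. Every commensurated subgroup of $\Gamma$ is finite, or is $S'$-arithmetic for some $S_\infty\subset S'\subset S$.
\end{thm}

In particular the Margulis--Zimmer conjecture holds for every finite $S$ as soon as $\bG$ has rank $\geq2$ at one archimedean place. We do not prove it in full generality. Our argument does not cover positive characteristic or groups of archimedean rank $\leq1$. It also leaves out irreducible lattices in products of groups $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$, where property (T) is not available for the second step.

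The proof goes as follows. In Section \ref{sec:stable} we attach to a cocycle a field of closed subgroups of $H$ that plays the role of the stable bundle in Oseledets' theorem, and we show that Haar measure on it is contracted at rate exactly $\lambda(T)$. Theorem \ref{thm:quantization} is deduced in Section \ref{sec:quantization}, and Theorem \ref{thm:main} in Section \ref{sec:groups}. We pass to lattices in Section \ref{sec:lattices}. For non-cocompact lattices we use the same integrability of the induction cocycle as in \cite{dlS}.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Notation}
Until Section \ref{sec:lattices}, $H$ is a second countable tdlc group and $\cB$ is the set of its compact open subgroups. This set is countable, and it is a basis of neighbourhoods of the identity. We fix $U\in\cB$.

For a closed subgroup $K\subset H$ and $V,V'\in\cB$, put
\[d_K(V,V')=\log[K\cap V:K\cap V\cap V'],\qquad\beta_K(V,V')=d_K(V,V')-d_K(V',V).\]
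We write $d=d_H$ and $D(V,V')=d(V,V')+d(V',V)$.

\begin{lemma}\label{lem:indices}
Let $V,V',V''\in\cB$.
\begin{enumerate}
\item\label{item:monotone} If $K\subset K'$, then $d_K(V,V')\leq d_{K'}(V,V')$.
\item\label{item:limit} If the closed subgroups $K_n$ decrease to $K$, then $d_{K_n}(V,V')=d_K(V,V')$ for all large $n$.
\item\label{item:triangle} $d_K(V,V'')\leq d_K(V,V')+d_K(V',V'')$.
\item\label{item:additive} $\beta_K(V,V'')=\beta_K(V,V')+\beta_K(V',V'')$.
\end{enumerate}
\end{lemma}
\begin{proof}
The integer $e^{d_K(V,V')}$ counts the cosets of $V\cap V'$ in $V$ that meet $K$. This gives (\ref{item:monotone}). It also gives (\ref{item:limit}), since these cosets are compact and finite in number. For (\ref{item:triangle}),
\begin{multline*}
[K\cap V:K\cap V\cap V'']\leq[K\cap V:K\cap V\cap V'\cap V'']\\
=[K\cap V:K\cap V\cap V']\,[K\cap V\cap V':K\cap V\cap V'\cap V''],
\end{multline*}
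and the last factor is at most $[K\cap V':K\cap V'\cap V'']$. Finally, if $m_K$ is a Haar measure on $K$, then $\beta_K(V,V')=\log m_K(K\cap V)-\log m_K(K\cap V')$, which proves (\ref{item:additive}).
\end{proof}

\subsection{Fields of subgroups}
Let $\alpha\colon G\times X\to H$ be a cocycle, so that $\alpha(gg',x)=\alpha(g,g'x)\alpha(g',x)$. Identities between functions on $X$ are understood almost everywhere, and $\int$ denotes integration against $\mu$.

A \emph{field} is a map $x\mapsto K(x)$ to the closed subgroups of $H$ such that $\{x\mid K(x)\cap O\neq\emptyset\}$ is measurable for every compact open $O\subset H$. The closure of an increasing union of a sequence of fields is a field. By compactness, so is a countable intersection of fields. For a field $K$ and $g\in G$, define the field
\[K^g(x)=\alpha(g,x)^{-1}K(gx)\alpha(g,x).\]
Then $(K^g)^{g'}=K^{gg'}$. If $V,V'$ are fields with values in $\cB$, then $d_K(V,V')$ is a measurable function on $X$, and
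\begin{equation}\label{eq:equivariance}
d_{K^g}(V^g,V'^g)=d_K(V,V')\circ g.
\end{equation}
In particular $d(U,U^g)=d(U^{g^{-1}},U)\circ g$. So $D(U,U^g)\in L_2(X)$ when $\alpha$ is square-integrable, which we assume from now on.

A field $W$ with values in $\cB$ is \emph{integrable} if $D(U,W)\in L_1(X)$. By Lemma \ref{lem:indices}, integrable fields are stable under finite intersections and under $W\mapsto W^g$. For every integrable $W$,
\begin{equation}\label{eq:exponent}
\lambda(g)=\lim_n\frac1n\int d(W^{g^n},W),
\end{equation}
because replacing $U$ by $W$ changes the integral by at most $\int D(U,W)$.

\subsection{Facts on unitary representations}\label{subsection:representations}
We use three classical results. In the first two, $G$ is a noncompact connected simple Lie group with finite center and $\pi$ is a unitary representation of $G$ without nonzero invariant vectors.
\begin{itemize}
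\item (Howe--Moore \cite{HM}) The matrix coefficients of $\pi$ vanish at infinity.
\item (Cowling \cite{Cowling}, see also \cite{CHH}) If $G$ has property (T), some tensor power of $\pi$ is weakly contained in the regular representation of $G$.
\item (See \cite[Proposition 2.3]{dlS}) If $G$ is a locally compact group with property (T), it carries a compactly supported probability measure $\nu$ such that $\|\pi(\nu)\|\leq\frac12$ for every unitary representation $\pi$ without nonzero invariant vectors.
\end{itemize}

\section{Stable subgroups}\label{sec:stable}

Fix an element $T\in G$. For an integrable field $W$ we write $W_n=W^{T^n}$, and we define
\[S_n=\bigcap_{m\geq n}W_m,\qquad N[W]=\overline{\bigcup_{n\geq0}S_n}.\]
The fields $S_n$ increase with $n$, and $S_n^T=S_{n+1}$. So $N[W]$ is a field of closed subgroups with $N[W]^T=N[W]$. An element of $H$ lies in $\bigcup_nS_n(x)$ when its forward orbit under conjugation by the cocycle eventually stays in $W$.

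It matters that we take the closure. Suppose that $X$ is a point, $T$ acts as the shift on $(\Z/2)^{\Z}$, and $W$ is the group of sequences that vanish at $0$. Then $[S_{n+1}:S_n]=2$ for all $n$, although $\lambda(T)=0$. The group $N[W]=(\Z/2)^{\Z}$ is compact, and it gives the right answer.

\subsection{The rate of contraction}
When $X$ is a point, the next proposition is closely related to a theorem of Baumgartner and Willis \cite{BW}, which computes the scale of an automorphism as a module on the closure of a contraction group. Their argument uses tidy subgroups. We use a counting argument modelled on the entropy of a stationary process.

\begin{prop}\label{prop:rate}
For every integrable field $W$, the field $N=N[W]$ satisfies
\[\int\beta_N(U^T,U)=\lambda(T).\]
\end{prop}

The proof rests on two lemmas. The first says that $N$ carries all of the contraction, and the second that it carries no expansion. Note that $d(W_0,W_1)$ and $d(W_1,W_0)$ are integrable.

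\begin{lemma}\label{lem:contraction}
$\displaystyle\int d_N(W_n,W_0)\geq\int d(W_n,W_0)-o(n)$.
\end{lemma}
\begin{proof}
Write $W_{[i,j]}=\bigcap_{i\leq m\leq j}W_m$, and for $k\geq1$ set
\[h_k=\int\log[W_{[1,k]}:W_{[0,k]}]=\int d_{W_{[1,k]}}(W_1,W_0).\]
By Lemma \ref{lem:indices} and dominated convergence, $h_k$ decreases to $h=\int\log[S_1:S_0]$. Adding one subgroup at a time and using \eqref{eq:equivariance}, we get
\begin{equation}\label{eq:entropy}
\int\log[W_n:W_{[0,n]}]=h_1+\dots+h_n,\qquad\int\log[S_n:S_0]=nh.
\end{equation}
We factor these two indices as
\begin{align*}
[W_n:W_{[0,n]}]&=[W_n:W_n\cap W_0]\,[W_n\cap W_0:W_{[0,n]}],\\
[S_n:S_0]&=[S_n:S_n\cap W_0]\,[S_n\cap W_0:S_0].
\end{align*}
Since $S_n\subset W_n$ and $S_0=S_n\cap W_{[0,n]}$, we have $[S_n\cap W_0:S_0]\leq[W_n\cap W_0:W_{[0,n]}]$. Therefore
\[d(W_n,W_0)-\log[S_n:S_n\cap W_0]\leq\log[W_n:W_{[0,n]}]-\log[S_n:S_0].\]
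By \eqref{eq:entropy}, the integral of the right-hand side is $\sum_{k\leq n}(h_k-h)=o(n)$. To finish, observe that $\log[S_n:S_n\cap W_0]=d_{S_n}(W_n,W_0)\leq d_N(W_n,W_0)$, because $S_n\subset N$.
\end{proof}

\begin{lemma}\label{lem:no_expansion}
$\displaystyle\int d_N(W_0,W_n)=o(n)$.
\end{lemma}
\begin{proof}
The union of the $S_m$ is dense in $N$. So the sets $S_m(N\cap W_1)$, which are open in $N$ and increase with $m$, cover $N$. Since $N\cap W_0$ is compact, there is a least integer $\tau=\tau(x)\geq0$ such that
\[N\cap W_0\subset S_\tau\,(N\cap W_1).\]
This inclusion depends only on which cosets of $W_1$ meet $N\cap W_0$ and $S_\tau$, so $\tau$ is measurable.

Fix $n$ and $0\leq j<n$. Suppose first that $\tau(T^jx)\leq n-j$. Transporting the inclusion above by $T^j$, we get at the point $x$
\[N\cap W_j\subset S_n\,(N\cap W_{j+1})\subset W_n\,(N\cap W_{j+1}).\]
So every coset $W_nh$ that meets $N\cap W_j$ also meets $N\cap W_{j+1}$. The numbers of such cosets are $e^{d_N(W_j,W_n)}$ and $e^{d_N(W_{j+1},W_n)}$. Hence in this case
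\[d_N(W_j,W_n)\leq d_N(W_{j+1},W_n).\]
If $\tau(T^jx)>n-j$, we use instead the triangle inequality
\[d_N(W_j,W_n)\leq d(W_j,W_{j+1})+d_N(W_{j+1},W_n).\]
Summing over $j$ and integrating gives
\[\int d_N(W_0,W_n)\leq\sum_{k=1}^n\int d(W_0,W_1)\,1_{\tau>k}.\]
The general term tends to $0$ by dominated convergence, so the sum is $o(n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rate}]
Since $N^T=N$, Lemma \ref{lem:indices}(\ref{item:additive}) and \eqref{eq:equivariance} give
\[\beta_N(W_1,W_0)=\beta_N(U^T,U)+\beta_N(W,U)\circ T-\beta_N(W,U).\]
The function $\beta_N(W,U)$ is integrable, so $\int\beta_N(U^T,U)=\int\beta_N(W_1,W_0)$. In the same way, for every $n$,
\[n\int\beta_N(W_1,W_0)=\int\beta_N(W_n,W_0)=\int d_N(W_n,W_0)-\int d_N(W_0,W_n).\]
By the two lemmas and the inequality $d_N\leq d$, the right-hand side equals $\int d(W_n,W_0)+o(n)$. Divide by $n$ and apply \eqref{eq:exponent}.
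\end{proof}

\subsection{Invariance under a commuting group}
The field $N[W]$ depends on $W$; for the trivial cocycle and a constant field it is $W$ itself. So it need not be invariant under the elements that commute with $T$. We repair this by shrinking $W$. This is the reason for allowing $W$ to depend on $x$.

\begin{prop}\label{prop:invariant_field}
Suppose that $G$ is countable and that $T$ is central in $G$. There is a field $N$ of closed subgroups such that $N^g=N$ for every $g\in G$, and
\[\int\beta_N(U^T,U)=\lambda(T).\]
\end{prop}
\begin{proof}
Since $T$ is central, $(W^g)_n=(W_n)^g$, and so $N[W^g]=N[W]^g$ for every integrable field $W$. Also $W\subset W'$ implies $N[W]\subset N[W']$.

Let $E_1\subset E_2\subset\cdots$ be nonempty finite sets with union $G$, and put
\[W^{(k)}=\bigcap_{g\in E_k}U^g,\qquad N^{(k)}=N[W^{(k)}],\qquad N=\bigcap_kN^{(k)}.\]
Given $g$ and $k$, choose $k'$ with $E_kg\subset E_{k'}$. Then $W^{(k')}\subset(W^{(k)})^g$, so $N\subset(N^{(k)})^g$. This holds for all $k$, so $N\subset N^g$. Applying this to $g^{-1}$ as well, we obtain $N^g=N$.

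The fields $N^{(k)}$ decrease. By Lemma \ref{lem:indices}(\ref{item:limit}), $\beta_{N^{(k)}}(U^T,U)$ converges pointwise to $\beta_N(U^T,U)$, and it is dominated by $D(U,U^T)$. Each of these functions has integral $\lambda(T)$ by Proposition \ref{prop:rate}, hence so does the limit.
\end{proof}

\section{Proof of Theorem \ref{thm:quantization}}\label{sec:quantization}

We keep the hypotheses of Theorem \ref{thm:quantization} and put $G=\Z\times F$. The first half of the next proof is the usual way of solving a cohomological equation with the help of a commuting action, as in \cite{KS,Shalom}.

\begin{lemma}\label{lem:integer}
Let $c\colon G\to L_2(X)$ be a map with values in the integer-valued functions, such that $c(gg')=c(g)\circ g'+c(g')$ for all $g,g'\in G$. Then $\int c(T)\in\Z$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be a finite symmetric generating set of $F$. Put
\[Mf=\frac1{|\Sigma|}\sum_{z\in\Sigma}f\circ z,\qquad b=\frac1{|\Sigma|}\sum_{z\in\Sigma}c(z).\]
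Spectral gap means that $1-M$ is invertible on $L_2^0(X)$. So there is a real function $u\in L_2^0(X)$ with $(1-M)u=b-\int b$.

For $z\in\Sigma$, expanding $c(Tz)=c(zT)$ gives $c(T)-c(T)\circ z=c(z)-c(z)\circ T$. Averaging over $z$ and using that $M$ commutes with $T$, we get
\[(1-M)c(T)=b-b\circ T=(1-M)(u-u\circ T).\]
The kernel of $1-M$ consists of the constants. Hence, with $\chi=\int c(T)$,
\[c(T)=\chi+u-u\circ T.\]
Since $c(T)$ is integer-valued, $f=e^{2\pi iu}$ satisfies $f\circ T=e^{2\pi i\chi}f$. A weakly mixing transformation has no eigenvalue other than $1$, so $\chi\in\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quantization}]
Let $N$ be given by Proposition \ref{prop:invariant_field}, and put
\[r(g)=\exp\beta_N(U^g,U)=\frac{[N\cap U^g:N\cap U^g\cap U]}{[N\cap U:N\cap U^g\cap U]}.\]
This is a function on $X$ with values in the positive rational numbers. Since $N$ is invariant, \eqref{eq:equivariance} and Lemma \ref{lem:indices}(\ref{item:additive}) give
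\[\beta_N(U^{gg'},U)=\beta_N(U^{gg'},U^{g'})+\beta_N(U^{g'},U)=\beta_N(U^g,U)\circ g'+\beta_N(U^{g'},U).\]
So for every prime $p$, the $p$-adic valuation $c_p(g)$ of $r(g)$ is an integer-valued cocycle. Comparing with the numerator and the denominator of $r(g)$, we see that
\begin{equation}\label{eq:valuations}
\sum_p|c_p(g)|\log p\leq D(U,U^g).
\end{equation}
In particular $c_p(g)\in L_2(X)$, and Lemma \ref{lem:integer} shows that $\chi_p=\int c_p(T)$ is an integer. By \eqref{eq:valuations}, $\sum_p|\chi_p|\log p<\infty$, so only finitely many $\chi_p$ are nonzero. By Proposition \ref{prop:invariant_field} and Fubini's theorem,
\[\lambda(T)=\int\log r(T)=\sum_p\chi_p\log p.\]
Thus $e^{\lambda(T)}=\prod_pp^{\chi_p}$ is rational.
\end{proof}

\section{Higher rank Lie groups}\label{sec:groups}

We now prove Theorem \ref{thm:main}, and we keep its hypotheses in this section. Define
\[\Phi(g)=\int D(U,U^g).\]
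By Lemma \ref{lem:indices} and \eqref{eq:equivariance}, $\Phi$ is symmetric and subadditive. It is also finite and measurable. So it is bounded on a set $E$ of positive Haar measure, hence on the neighbourhood $EE^{-1}$ of the identity, and hence on every compact set.

\subsection{Subexponential growth}

\begin{prop}\label{prop:subexponential}
For every compact set $Q\subset G$, we have $\sup_{g\in Q^n}\Phi(g)=o(n)$.
\end{prop}
\begin{proof}
Let $\mathfrak a$ be a maximal split abelian subspace of the Lie algebra of $G$. Let $Y_1,\dots,Y_r$ be the basis of $\mathfrak a$ dual to a system of simple roots. Fix $Y\in\{\pm Y_1,\dots,\pm Y_r\}$ and put $a_t=\exp(tY)$. The group $(a_t)$ lies in one simple factor of $G$, which is ergodic. By the Howe--Moore theorem, $a_t$ is mixing for $t\neq0$.

Since $r\geq2$, some simple root vanishes on $Y$. A nonzero vector in this root space and its image under the Cartan involution generate a copy of $\mathfrak{sl}_2(\R)$ that commutes with $Y$. So $(a_t)$ commutes with a free group $F$ of rank $2$, which is a discrete subgroup of a simple factor $G'$ of $G$.

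We claim that $F$ has spectral gap. The group $G'$ is ergodic and has property (T). By Cowling's theorem, some tensor power of $L_2^0(X)$ is weakly contained in the regular representation of $G'$, whose restriction to $F$ is a multiple of the regular representation of $F$. If $F$ had almost invariant vectors in $L_2^0(X)$, it would have some in this tensor power, and $F$ would be amenable. This proves the claim.

For $t>0$ we may therefore apply Theorem \ref{thm:quantization} to the action of $\Z\times F$ in which $T$ acts as $a_t$. It shows that $\lambda(a_t)$ is the logarithm of a rational number. On the other hand, the function $t\mapsto\int d(U^{a_t},U)$ is subadditive and locally bounded. So $\frac1t\int d(U^{a_t},U)$ has a limit $\lambda_Y$ as $t\to\infty$, and $\lambda(a_t)=t\lambda_Y$ for all $t>0$. These numbers lie in a countable set, so $\lambda_Y=0$.

Applying this to $Y_j$ and $-Y_j$, we get $\Phi(\exp tY_j)=o(|t|)$ for every $j$. By the Cartan decomposition, every $g\in Q^n$ can be written as
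\[g=k\exp(t_1Y_1)\cdots\exp(t_rY_r)k',\]
with $k,k'$ in a maximal compact subgroup and $|t_j|\leq Cn$, where $C$ depends only on $Q$. The proposition follows from the subadditivity of $\Phi$.
\end{proof}

\subsection{From subexponential growth to an invariant field}
Let $L_2(H)$ be defined by a left Haar measure, and let $L_h$ denote left translation. Let $\sigma$ be the unitary representation of $H$ on $L_2(H)$ by conjugation, normalized by the square root of the modular function. Then $\sigma(h)L_{h'}\sigma(h)^{-1}=L_{hh'h^{-1}}$.

\begin{lemma}\label{lem:canonical}
There is a Borel map $\xi\mapsto V_\xi$ from $L_2(H)\setminus\{0\}$ to $\cB$ such that $V_{\sigma(h)\xi}=hV_\xi h^{-1}$ for all $h$ and $\xi$.
\end{lemma}
\begin{proof}
For $k\geq1$, let $B_k=\{h\in H\mid\|L_h\xi-\xi\|<\|\xi\|/k\}$. This is an open neighbourhood of the identity. It is relatively compact, because the coefficients of the regular representation vanish at infinity. The closures of the $B_k$ decrease to the compact group $K=\{h\mid L_h\xi=\xi\}$. This group normalizes the compact open subgroup $U'=\bigcap_{h\in K}hUh^{-1}$, so $KU'\in\cB$. By compactness, $B_k\subset KU'$ for large $k$, and then $B_k$ generates a compact open subgroup.

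Let $V_\xi$ be the group generated by $B_k$, for the least $k$ such that this group is compact. The equivariance is clear from the construction. For given $k$ and $V\in\cB$, the condition $B_k\subset V$ is closed in $\xi$. Since $\cB$ is countable, the map is Borel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Define a unitary representation $\pi$ of $G$ on $L_2(X;L_2(H))$ by
\[(\pi(g)f)(gx)=\sigma(\alpha(g,x))f(x).\]
For $V\in\cB$, let $e_V$ be the indicator function of $V$, normalized in $L_2(H)$. Then $\sigma(h)e_V=e_{hVh^{-1}}$ and $\langle e_V,e_{V'}\rangle=e^{-D(V,V')/2}$. If $f_0$ is the constant function equal to $e_U$, Jensen's inequality gives
\begin{equation}\label{eq:coefficient}
\langle\pi(g)f_0,f_0\rangle=\int e^{-D(U,U^g)/2}\geq e^{-\Phi(g)/2}.
\end{equation}
Suppose that $\pi$ has no nonzero invariant vector. Let $\nu$ be the measure of \S\ref{subsection:representations} and $Q$ its support. Then for every $n$,
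\[2^{-n}\geq\langle\pi(\nu)^nf_0,f_0\rangle\geq\exp\Big(-\frac12\sup_{g\in Q^n}\Phi(g)\Big).\]
This contradicts Proposition \ref{prop:subexponential}.

So there is a nonzero $f$ with $f(gx)=\sigma(\alpha(g,x))f(x)$. By ergodicity, $f(x)\neq0$ almost everywhere. The field $V(x)=V_{f(x)}$ given by Lemma \ref{lem:canonical} has the required equivariance.
\end{proof}

\section{Passing to lattices}\label{sec:lattices}

\subsection{Facts on lattices}
Let $G$ and $\Gamma$ be as in Theorem \ref{thm:MZ}. The group $\Gamma$ is finitely generated, and we write $|\gamma|$ for a word length. A Borel section $s\colon G/\Gamma\to G$ defines the induction cocycle
\[\alpha_0(g,x)=s(gx)^{-1}g\,s(x)\in\Gamma.\]
We need the following facts.
\begin{enumerate}
\item[(a)] The section can be chosen so that $x\mapsto|\alpha_0(g,x)|$ belongs to $L_2(G/\Gamma)$ for every $g\in G$. This is obvious when $\Gamma$ is cocompact. In general it is proved in \cite[\S2]{Shalom}, using the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}. See also \cite[\S5]{dlS}, where these functions are shown to have exponential moments.
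\item[(b)] Every normal subgroup of $\Gamma$ is finite or has finite index. The same holds for $S$-arithmetic groups of $S$-rank $\geq2$. This is Margulis' normal subgroup theorem \cite[Chapters IV and VIII]{Margulis}.
\item[(c)] The product $G_1$ of the Kazhdan factors of $G$ has real rank $\geq2$, and each of its simple factors is ergodic on $G/\Gamma$.
\end{enumerate}
In (c), ergodicity follows from irreducibility. As for the rank, there is something to check only when $G$ has a Kazhdan factor of rank one. Such a factor has absolute type $C_n$ with $n\geq3$, or $F_4$. By arithmeticity \cite[Chapter IX]{Margulis}, all simple factors of $G$ have the same absolute type. Every noncompact simple Lie group of these types has property (T), so $G_1=G$.

\subsection{Commensurating and normalizing}

\begin{prop}\label{prop:outer}
Let $\rho\colon\Gamma\to\Delta$ be a homomorphism to an arbitrary group, and let $\Lambda\subset\Delta$ be a subgroup commensurated by $\rho(\Gamma)$. Then $\rho(\Gamma)$ normalizes a subgroup of $\Delta$ that is commensurable with $\Lambda$.
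\end{prop}
\begin{proof}
We may assume that $\Delta$ is generated by $\Lambda$ and $\rho(\Gamma)$. Then $\Lambda$ is commensurated in $\Delta$, so its orbits in $\Delta/\Lambda$ are finite. As $\Gamma$ is finitely generated, $\Delta/\Lambda$ is countable. Let $H$ be the closure of the image of $\Delta$ in the permutation group of $\Delta/\Lambda$; this is Schlichting's completion \cite{Schlichting,SW}. It is a second countable tdlc group. The stabilizer $U$ of the base point is compact and open, and its preimage in $\Delta$ is $\Lambda$. The preimage of any compact open subgroup of $H$ is commensurable with $\Lambda$. So it is enough to show that the image of the resulting homomorphism $\varphi\colon\Gamma\to H$ normalizes a compact open subgroup.

By the triangle inequality, $D(U,\varphi(\gamma)^{-1}U\varphi(\gamma))\leq C|\gamma|$ for some constant $C$. By (a), the cocycle $\alpha=\varphi\circ\alpha_0$ is square-integrable. By (c), Theorem \ref{thm:main} applies to its restriction to $G_1$, and gives a $G_1$-equivariant field $V\colon G/\Gamma\to\cB$. Define $\Psi\colon G\to\cB$ by
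\[\Psi(s(x)\gamma)=\varphi(\gamma)^{-1}V(x)\varphi(\gamma).\]
Then $\Psi(y\gamma)=\varphi(\gamma)^{-1}\Psi(y)\varphi(\gamma)$ for $y\in G$ and $\gamma\in\Gamma$. For $g\in G_1$ we have $g\,s(x)\gamma=s(gx)\alpha_0(g,x)\gamma$, so the equivariance of $V$ gives $\Psi(gy)=\Psi(y)$ for almost every $y$. We may thus regard $\Psi$ as a measurable map on the connected group $G_2=G/G_1$, in which the image of $\Gamma$ is dense.

Since $\cB$ is countable, some level set $E\subset G_2$ of $\Psi$ has positive measure. Right translation by $\Gamma$ permutes the level sets, so $E\gamma$ is equal to $E$ or disjoint from it, up to null sets. There is an open neighbourhood $O$ of the identity in $G_2$ such that $E\cap Eh$ has positive measure for all $h\in O$. Hence $E$ is invariant under every $\gamma$ whose image lies in $O$. The stabilizer of $E$ modulo null sets is a closed subgroup of $G_2$. It contains $O$ by density, so it is all of $G_2$. Therefore $E$ is conull, $\Psi$ is essentially constant, and its value is normalized by $\varphi(\Gamma)$.
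\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:MZ}]
By Proposition \ref{prop:outer} with $\Delta=\Gamma$, a commensurated subgroup of $\Gamma$ is commensurable with a normal subgroup. By (b), it is finite or has finite index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tdlc}]
Apply Proposition \ref{prop:outer} with $\Delta=H$ and with a compact open subgroup $U$ as $\Lambda$. We get a subgroup $V$, commensurable with $U$ and normalized by $\varphi(\Gamma)$. In the proof, $V$ is the preimage of an open subgroup under a homomorphism that is continuous on the open subgroup $\langle U,\varphi(\Gamma)\rangle$. So $V$ is open, and being commensurable with $U$, it is compact.

The subgroup $\varphi^{-1}(V)$ is normal in $\Gamma$. If it has finite index, $\varphi(\Gamma)$ is relatively compact. Otherwise it is finite by (b), and then $\varphi$ has finite kernel and discrete image.
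\end{proof}

For $S$-arithmetic groups we need one more lemma, which goes back to Venkataramana \cite{Venky}. We recall the argument. The hypotheses are those of Theorem \ref{thm:Sarithmetic}, and $\Gamma_0=\Gamma\cap\bG(\cO_{S_\infty})$.

\begin{lemma}\label{lem:intermediate}
Every group $\Gamma'$ with $\Gamma_0\subset\Gamma'\subset\Gamma$ is $S'$-arithmetic for some $S_\infty\subset S'\subset S$.
\end{lemma}
\begin{proof}
We take closures in $\prod_{v\in S\setminus S_\infty}\bG(k_v)$. By strong approximation \cite[Theorem 7.12]{PR}, $\overline{\Gamma_0}$ is compact and open, so $\overline{\Gamma'}$ is open. Every proper open subgroup of $\bG(k_v)$ is compact \cite{Prasad}. So if the projection of $\overline{\Gamma'}$ to $\bG(k_v)$ is not compact, it is onto. In that case $\overline{\Gamma'}\cap\bG(k_v)$ is open and normal in $\bG(k_v)$, and hence equal to it. Thus $\overline{\Gamma'}$ is the product of some of the factors $\bG(k_v)$ and of a compact open subgroup of the remaining ones. This means that $\Gamma\cap\overline{\Gamma'}$ is $S'$-arithmetic for some $S'$.

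Finally $\overline{\Gamma'}=\Gamma'\overline{\Gamma_0}$, so $\Gamma\cap\overline{\Gamma'}=\Gamma'(\Gamma\cap\overline{\Gamma_0})$. Since $\Gamma_0$ has finite index in $\Gamma\cap\overline{\Gamma_0}$, the group $\Gamma'$ has finite index in $\Gamma\cap\overline{\Gamma'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Sarithmetic}]
The group $\Gamma_0$ is an irreducible lattice in the product of the noncompact groups $\bG(k_v)$, $v\in S_\infty$, and this product satisfies the hypotheses of Theorem \ref{thm:MZ}. Let $\Lambda$ be a commensurated subgroup of $\Gamma$. By Proposition \ref{prop:outer} applied to the inclusion $\Gamma_0\subset\Gamma$, there is a subgroup $\Lambda'\subset\Gamma$ that is commensurable with $\Lambda$ and normalized by $\Gamma_0$. By Lemma \ref{lem:intermediate}, the group $\Gamma'=\Lambda'\Gamma_0$ is $S'$-arithmetic, and its $S'$-rank is at least $2$. By (b), its normal subgroup $\Lambda'$ is finite or has finite index. So $\Lambda$ is finite or $S'$-arithmetic.
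\end{proof}

\end{document}
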